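# Embedded Resolution of Threefolds in Arbitrary Characteristic after Enlarging the Ambient Space

Claude

*Autonomous unpublished manuscript*

# 1. Introduction

This paper proves that a singular threefold has an embedded resolution in every characteristic, provided the dimension of the ambient space exceeds the local embedding dimension by an absolute constant. The resolution is a sequence of blowups in regular centers lying over the singular locus. In higher dimension, the same method shows that embedded resolution in sufficiently large ambient spaces is equivalent to non-embedded log resolution.

The proof uses neither the order function nor coefficient ideals. The unused coordinates of the ambient space serve to record a non-embedded resolution in a family of regular subvarieties. After that, the choice of centers is combinatorial.

## 1.1 Resolution of singularities

**Definition.** Let $W$ be a regular scheme, $X\subsetneq W$ an irreducible closed subset, and $T$ a closed subset with $\operatorname{Sing}(X)\subseteq T\subsetneq X$. An *embedded resolution* of $(X,T)$ in $W$ is a finite sequence of blowups $\pi:W'\to W$ such that:

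1. Each center is regular, lies over $T$, and has simple normal crossings with the exceptional divisor created so far.
2. The set $E'=\pi^{-1}(T)$ is a simple normal crossings divisor.
3. The strict transform $X'$ is regular and transversal to $E'$.

For $T=\operatorname{Sing}(X)$ we speak of an embedded resolution of $X$.

In that case the total transform $X'\cup E'$ has simple normal crossings, and $\pi$ is an isomorphism outside $\operatorname{Sing}(X)$. So all four requirements of [Per20, §1.1] hold, and the centers are permissible in the sense of [Per20, §1.3].

**Definition.** Let $V$ be a reduced scheme and $T\supseteq\operatorname{Sing}(V)$ a nowhere dense closed subset. A *log resolution* of $(V,T)$ is a projective morphism $\sigma:Y\to V$ which is an isomorphism over $V\setminus T$, such that $Y$ is regular and $\sigma^{-1}(T)$ is a simple normal crossings divisor.

## 1.2 State of the art

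In characteristic zero, both kinds of resolution exist by Hironaka's theorem [Hir64]. In positive characteristic, embedded resolution of surfaces goes back to Abhyankar [Abh66]. Cossart, Jannsen and Saito [CJS20] proved it for excellent surfaces in any codimension. Perlega [Per20] gave a proof in ambient dimension three with an upper semicontinuous invariant, and recorded the case of threefolds as open. The cycles found by Hauser and Perlega [HP19] illustrate why such invariants are hard to extend.

Cossart and Piltant [CP08, CP09, CP19] proved non-embedded resolution of threefolds. Their morphism comes from patching local uniformizations, and it is not constructed from blowups in regular centers of an ambient space.

Recently, Perry and Schreieder [PS26] sketched a proof that projective resolutions exist when the characteristic is large compared with the dimension. They also report an anonymous Lean project containing a proof of resolution in arbitrary positive characteristic. We have not examined that project and do not know whether it treats embedded resolution. Further announcements are [Hu26, Tia26]. None of these works is used here.

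The closest ancestor of our method is Teissier's proposal to resolve a variety by a toric morphism after adding coordinates [GT00, Tei14]. Tevelev [Tev14] showed, starting from an existing resolution, that this can be done after a Veronese embedding of high degree. From these works we take the idea that the added coordinates should generate the boundary monomials of a resolution.

The ambient space in Tevelev's theorem depends on the resolution, and the toric morphism need not be an isomorphism outside the singular locus. Here the ambient space is given, the number of extra dimensions depends only on $\dim X$, and every center lies over the singular locus.

## 1.3 Results

Let $K$ be an algebraically closed field of arbitrary characteristic. For a variety $X$ over $K$, write $\operatorname{edim}X$ for the largest dimension of a Zariski tangent space at a closed point of $X$.

**Theorem 1.** *Let $W$ be a regular quasi-projective variety over $K$ and $X\subset W$ a subvariety of dimension at most three. If*
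$$\dim W\geq \operatorname{edim}X+22,$$
*then every pair $(X,T)$ has an embedded resolution in $W$.*

In particular, for every threefold $X\subset W$, the variety $X\times 0$ has an embedded resolution in $W\times\mathbb A^{22}$.

For arbitrary dimension, set
$$r_i=(i+1)(i+2),\qquad N(d)=d-1+\sum_{i=1}^d r_i .$$

**Theorem 2.** *For each $d\geq1$, the following are equivalent.*

(a) *Every pair $(V,T)$, with $V$ a quasi-projective variety over $K$ of dimension at most $d$, has a log resolution.*

(b) *If $W$ is a regular quasi-projective variety over $K$ and $X\subset W$ is a subvariety with $\dim X\leq d$ and $\dim W\geq\operatorname{edim}X+N(d)$, then every pair $(X,T)$ has an embedded resolution in $W$.*

Without a bound on the number of added dimensions, the threefold result extends to mixed characteristic and to imperfect fields.

**Theorem 3.** *Let $W$ be a regular integral scheme, quasi-projective over an excellent ring, and let $(X,T)$ be a pair in $W$ with $\dim X\leq 3$. Then there is a vector bundle $\mathbb V\to W$ such that $(X,T)$, placed in the zero section, has an embedded resolution in $\mathbb V$. If $W$ is affine, the bundle can be taken trivial.*

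These results do not settle the classical problem for a singular threefold in a regular fourfold when the ambient space may not be enlarged. Moreover, our centers need not be contained in the strict transform of $X$, and the process is not canonical. We have not optimized the constants.

## 1.4 Structure of the paper

Chapter 2 introduces arrangements of regular subschemes and the reserve, which counts unused coordinates. Chapter 3 explains the strategy. Chapter 4 shows that a resolving family yields an embedded resolution, and Chapter 5 constructs such families. The theorems are proved in Chapter 6.

## 1.5 Notation, conventions and prerequisites

All schemes are quasi-projective over an excellent ring, except where a morphism is only said to be proper. Closed subsets carry the reduced structure, and $I_Z$ denotes the ideal sheaf of $Z$. Subvarieties are closed and irreducible. Centers may be disconnected. We abbreviate "simple normal crossings" to *snc*.

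For a dense open subset $U\subseteq V$, a blowup of $V$ is *$U$-admissible* if it is the blowup of an ideal which is trivial on $U$.

We use the following published results.

**(P1)** [CJS20] Let $S$ be a nowhere dense closed subset of dimension at most two in a regular excellent scheme. There is a finite sequence of blowups after which the strict transform of $S$ is regular and transversal to the exceptional divisor. Each center is regular, lies in the strict transform of $S$, and has snc with the exceptional divisor. If we also blow up the last strict transform, the preimage of $S$ becomes an snc divisor.

**(P2)** A reduced separated excellent scheme of dimension at most three admits a proper birational morphism from a regular scheme which is an isomorphism over the regular locus [CP19, Theorem 1.1]. A nonzero ideal on a regular integral excellent scheme of dimension at most three becomes invertible after finitely many blowups in regular centers over its zero set [CP08, Proposition 4.4].

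**(P3)** A composition of $U$-admissible blowups is $U$-admissible. A proper morphism which is an isomorphism over $U$ is dominated by a $U$-admissible blowup [RG71, 5.1.4 and 5.7.12].

We also use Bertini's theorem for hyperplane sections, general linear projections, and the dimension formula [Mat86, Theorem 15.6].

# 2. Basic concepts and techniques

Throughout this chapter, $W$ is regular and integral.

## 2.1 Arrangements and monomials

**Definition.** An *arrangement* on $W$ is a finite family $\mathcal B=(B_1,\dots,B_s)$ of proper closed subsets with the following property. At each point $a$, the ideals of the members through $a$ are generated by pairwise disjoint subsets of one regular system of parameters of $\mathcal O_{W,a}$.

Members may be empty or disconnected, and may have any codimension. The components of an snc divisor $E$ form an arrangement. A regular closed subset is transversal to $E$ if it can be added to this arrangement.

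**Definition.** A *monomial* is an ideal $\mathcal B^m=\prod_i I_{B_i}^{m_i}$, given together with its exponent $m\in\mathbb N^s$. We say that $\mathcal B^m$ *divides* $\mathcal B^n$ at $a$ if $m_i\leq n_i$ whenever $a\in B_i$. Two monomials are *comparable* if at each point one divides the other. An *elementary blowup* is the blowup of $B_i\cap B_j$ for some $i\neq j$.

**Lemma 2.1.** *Let $W'\to W$ be the blowup of $B_i\cap B_j$, with exceptional divisor $F$. Then $F$ and the strict transforms $B_l'$ form an arrangement, $B_i'\cap B_j'=\emptyset$, and*
$$I_{B_l}\mathcal O_{W'}=\begin{cases}I_{B_l'}\,I_F& l\in\{i,j\},\\ I_{B_l'}&\text{otherwise.}\end{cases}$$

*Proof.* Let $R$ be the local ring at a point of the center. Let $z_1,\dots,z_c$ be the parameters belonging to $B_i$ and $B_j$, where $z_1$ belongs to $B_i$, say.

In the $z_1$-chart, $F$ is defined by $z_1$. Its coordinate ring is the polynomial ring over $R/(z_1,\dots,z_c)$ in the quotients $z_l/z_1$ with $l>1$. Consider a point over the closed point of $R$. There, $z_1$, the quotients which vanish at the point, and the remaining parameters of $R$ are part of a regular system of parameters.

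The member $B_i'$ misses this chart. The member $B_j'$ is defined by the quotients of its parameters by $z_1$. All other members keep their equations. ∎

Thus the pullback of a monomial is a monomial whose exponent at $F$ is $m_i+m_j$. Divisibility at a point is inherited by the points above it.

The next lemma is the usual Euclidean algorithm for monomials; compare [Gow05] for the case of divisors.

**Lemma 2.2.** *Two monomials become comparable after finitely many elementary blowups whose centers lie over the zero sets of both monomials.*

*Proof.* Let $g$ be the difference of their exponents. Call $(i,j)$ *bad* if $g_i>0>g_j$ and $B_i\cap B_j\neq\emptyset$. The monomials are comparable when there is no bad pair.

Otherwise, choose a bad pair for which $\Delta=g_i-g_j$ is maximal, and blow up $B_i\cap B_j$. Both monomials vanish on this center. The pair $(i,j)$ is no longer bad, and the new entry of $g$ is $g_F=g_i+g_j$, so $g_j<g_F<g_i$.

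If $B_l'$ meets $F$, then $B_l$ meets both $B_i$ and $B_j$. Hence $g_F>0>g_l$ implies $g_F-g_l<g_i-g_l\leq\Delta$. Likewise, $g_l>0>g_F$ implies $g_l-g_F<g_l-g_j\leq\Delta$.

So either $\Delta$ drops, or it stays the same and fewer bad pairs attain it. ∎

## 2.2 Monomial extensions of a regular local ring

The following fact is standard in toroidal geometry. We give a proof that needs no ground field.

**Lemma 2.3.** *Let $O$ be a regular local ring and $x_1,\dots,x_t$ part of a regular system of parameters. Let $w_1,\dots,w_t$ be a basis of the group of Laurent monomials in the $x_l$. Suppose that each $x_l$ lies in the monoid generated by $w_1,\dots,w_c,w_{c+1}^{\pm1},\dots,w_t^{\pm1}$. Let $O'$ be the localization of*
$$O[w_1,\dots,w_c,w_{c+1}^{\pm1},\dots,w_t^{\pm1}]$$
*at a prime containing $w_1,\dots,w_c$ and the maximal ideal of $O$. Then $O'$ is regular, and $w_1,\dots,w_c$ are part of a regular system of parameters.*

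*Proof.* Let $\delta$ be the transcendence degree of the residue field extension. The dimension formula gives $\dim O'=\dim O-\delta$.

No $x_l$ is a unit in $O'$, so each $x_l$ is divisible by one of $w_1,\dots,w_c$. Therefore $O'/(w_1,\dots,w_c)$ is a quotient of a localization of a Laurent polynomial ring in $t-c$ variables over $O/(x_1,\dots,x_t)$. This localization is regular of dimension
$$(\dim O-t)+(t-c)-\delta=\dim O'-c.$$
So the maximal ideal of $O'$ is generated by $w_1,\dots,w_c$ and $\dim O'-c$ further elements. ∎

## 2.3 The reserve

In this section, $W$ is a variety over $K$ and $X\subsetneq W$ is a subvariety.

**Definition.** Let $\mathcal B$ be an arrangement and $a\in X$ a closed point. Let $\rho_a(X,\mathcal B)$ be the dimension of the image of $I_{X,a}$ in
$$\mathfrak m_a\Big/\Big(\mathfrak m_a^2+\sum_{B_i\ni a}I_{B_i,a}\Big).$$
The *reserve* of $X$ is $\rho(X,\mathcal B)=\min_a\rho_a(X,\mathcal B)$.

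Thus $\rho_a$ is the largest number of equations of $X$ which, together with the parameters defining the members through $a$, are part of a regular system of parameters. For the empty arrangement,
$$\rho(X,\emptyset)=\dim W-\operatorname{edim}X.$$

**Lemma 2.4.** *Consider only centers that do not contain $X$, and replace $X$ by its strict transform after each blowup.*

1. *Adding a regular divisor to the arrangement lowers the reserve by at most one. Omitting members, or replacing several members by their intersection, does not lower it.*
2. *An elementary blowup does not lower the reserve.*
3. *Let $E$ be an snc divisor and $Z\subset X$ a regular center having snc with $E$. Then $\rho(X',E')\geq\rho(X,E)$, where $E'$ is the preimage of $E\cup Z$.*

*Proof.* Assertion 1 follows from the definition. For the others, let $a'\in X'$ be a closed point over $a$, and let $u_1,\dots,u_\rho\in I_{X,a}$ realize $\rho_a$.

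For assertion 2, the proof of Lemma 2.1 shows that the $u_l$ and the equations of the new members through $a'$ are part of a regular system of parameters. The $u_l$ vanish on $X'$.

For assertion 3, we may assume $a\in Z$. The $u_l$ lie in $I_{Z,a}$ and are independent modulo $\mathfrak m_a^2$ and the equations of the components of $E$. So there is a regular system of parameters which contains those equations and the $u_l$, and a subset of it which contains the $u_l$ and defines $Z$.

The strict transform $X'$ misses the $u_l$-charts, since there $u_l$ defines the exceptional divisor and vanishes on $X'$. So $a'$ lies in the chart of another parameter $z$. The functions $u_l/z$ vanish on $X'$. Together with the equations of the components of $E'$ through $a'$, they are part of a regular system of parameters. ∎

# 3. Obstructions and our strategy

This chapter is only motivation.

A projective resolution of $X$ is the blowup of an ideal $(f_0,\dots,f_r)$, whose zero scheme is usually singular. Suppose that the ambient space has coordinates $u_0,\dots,u_r$ which vanish on $X$ and do not occur in the $f_i$. Then the graph
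$$Z=V(u_0-f_0,\dots,u_r-f_r)$$
is regular and cuts out exactly this ideal on $X$. Blowing up $Z$ makes the strict transform of $X$ regular.

This is not an embedded resolution. The center does not lie over $\operatorname{Sing}(X)$. Also, the total transform contains a projective bundle over $Z\cap X$, which may be very singular.

We therefore never blow up $Z$. We first turn the preimage of $\operatorname{Sing}(X)$ into a divisor $E$. Then we use elementary blowups inside $E$ for the arrangement formed by $E$ and $Z$. These blowups adjoin Laurent monomials to the local rings of $X$, which in general does not make them regular.

**Example.** In characteristic two, let $V$ be the plane curve parametrized by $e=x^4$ and $z=x^6+x^7$. Elementary blowups for the two coordinate axes adjoin monomials
$$e^az^b=x^{4a+6b}(1+x)^b,\qquad 4a+6b\geq0.$$
If $4a+6b=0$, then $b$ is even. Otherwise the order is at least two. So all local rings obtained over the origin lie in $K[[x^2,x^3]]$, and the curve stays singular.

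The difficulty is that the uniformizer $x$ is not a unit times a Laurent monomial in the equations of the arrangement. We remove it by using several graphs, whose divisors on the resolution differ by its boundary components.

The boundary of a $d$-dimensional resolution can be arranged to consist of $d$ regular divisors. So $d+1$ graphs suffice, however complicated the resolution is. This is the source of the uniform bounds.

# 4. Combinatorial resolution along a resolving family

In this chapter, $W$ is regular and integral, $E$ is an snc divisor, and $V\subsetneq W$ is a closed subset such that $V\setminus E$ is regular and dense in $V$. No ground field is needed.

## 4.1 Definition and associated exponents

**Definition.** Closed subsets $Z_0,\dots,Z_q$ of $W$ form a *resolving family* for $(V,E)$ if the following hold.

1. Together with the components of $E$, they form an arrangement.
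2. We have $Z_0\cap V\subseteq E$, and the blowup $\sigma:Y\to V$ of $I_{Z_0}\mathcal O_V$ is a log resolution of $(V,V\cap E)$.
3. The divisor $D=\sigma^{-1}(E)$ is a union of regular divisors $D_1,\dots,D_q$ such that
$$I_{Z_j}\mathcal O_Y=I_{Z_0}\mathcal O_Y\cdot\mathcal O_Y(-D_j)\qquad(1\leq j\leq q).$$

Fix such a family, and let $\mathcal B=(B_1,\dots,B_s)$ be the arrangement in condition 1. Every member meets $V$ only inside $E$.

Let $y\in D$, and let $x_1,\dots,x_t$ be local equations of the components of $D$ through $y$. Each ideal $I_{B_i}\mathcal O_{Y,y}$ is generated by a monomial in the $x_l$. Its exponents define a homomorphism
$$\varphi_y:\mathbb Z^s\longrightarrow\mathbb Z^t .$$
This map is surjective by condition 3, because each $D_j$ has at most one component through $y$. Hence the monoid $\varphi_y^{-1}(\mathbb N^t)$ is isomorphic to $\mathbb N^t\oplus\mathbb Z^{s-t}$.

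The map $\varphi_y$ depends only on which components of $D$ contain $y$. We can therefore fix a finite set $\Gamma\subset\mathbb Z^s$ containing generators of all these monoids. Write $m=m_+-m_-$ for the decomposition into positive and negative parts.

## 4.2 The choice of centers

**Lemma 4.1.** *There is a sequence of elementary blowups $\pi:W'\to W$, all with centers over $E$, with the following property. Let $V'$ be the strict transform of $V$ and $E'=\pi^{-1}(E)$. Then at each point $a'\in V'\cap E'$:*

(a) *No strict transform of any $Z_j$ passes through $a'$.*

(b) *For each $m\in\Gamma$, one of the pullbacks of $\mathcal B^{m_+}$ and $\mathcal B^{m_-}$ divides the other.*

*Proof.* Consider the finitely many monomials $I_{Z_j}$ and $\mathcal B^{m_\pm}$ with $m\in\Gamma$. On $V$ they vanish only inside $E$. So there is a $k\geq1$ such that
$$I_E^{k-1}\mathcal O_V\subseteq M\mathcal O_V$$
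for each of these monomials $M$. By Lemma 2.2, we can make each $M$ comparable with $I_E^k$, using centers over $E$.

Let $a'$ be a point of the resulting strict transform of $V$ lying over $E$, and let $e$ be a local equation of $E$. If $I_E^k$ divided $M$ at $a'$, then $e^{k-1}\in(e^k)$ in the local ring of the strict transform. This is impossible, since $e$ is a nonzerodivisor in the maximal ideal.

So $M$ divides $I_E^k$ at $a'$. The strict transform of $Z_j$ has exponent one in the pullback of $I_{Z_j}$ and exponent zero in that of $I_E^k$. This proves (a).

Let $\widetilde M$ be the monomial whose exponents are the minima of those of $M$ and $I_E^k$. It vanishes only over $E$, and it agrees with $M$ at every such point $a'$. For each $m\in\Gamma$, apply Lemma 2.2 to the two monomials obtained in this way from $\mathcal B^{m_+}$ and $\mathcal B^{m_-}$. The centers again lie over $E$. We obtain (b), and (a) is preserved. ∎

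At each stage, the preimage of $E$ is a union of divisorial members of the arrangement. So it is an snc divisor, and the next center has snc with it.

## 4.3 The local rings after blowup

Fix $a'\in V'\cap E'$. Put $a=\pi(a')$, $R=\mathcal O_{W,a}$ and $R'=\mathcal O_{W',a'}$. Let $e_1,\dots,e_c$ be equations of the components of $E'$ through $a'$.

By Lemma 4.1(a), each ideal $I_{B_i}R'$ is generated by a monomial in the $e_l$. Choose $b_i\in I_{B_i,a}$ generating it. There is a homomorphism $\psi:\mathbb Z^s\to\mathbb Z^c$ such that
$$b^m=\text{unit}\cdot e^{\psi(m)}\qquad(m\in\mathbb Z^s).$$
Consider the subring
$$S=R\Big[\tfrac{I_{B_1,a}}{b_1},\dots,\tfrac{I_{B_s,a}}{b_s}\Big]\big[\,b^m:\psi(m)\in\mathbb N^c\,\big]\subseteq R'.$$

**Lemma 4.2.** *The ring $R'$ is a localization of $S$, and $\psi$ is surjective.*

*Proof.* Let $\widetilde S\subseteq R'$ be the localization of $S$ at the contraction of the maximal ideal of $R'$. We prove two statements by induction along the sequence of blowups:

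- The local ring at the image of $a'$ is contained in $\widetilde S$.
- The ideal of each member of the current arrangement extends to an ideal of $\widetilde S$ of the form $(b^m)$.

Both hold at the start, by the definition of $S$.

Suppose that the next center is the intersection of two members with extended ideals $(b^m)$ and $(b^n)$. The sum of these ideals is invertible in the local ring $R'$, so one generator divides the other there. Say $b^{n-m}\in R'$. Then $\psi(n-m)\in\mathbb N^c$, so $b^{n-m}\in S$.

Thus the ideal of the center is generated by $b^m$ in $\widetilde S$. By the universal property of blowups, $\widetilde S$ dominates a local ring of the blowup. Since $R'$ dominates $\widetilde S$, this is the local ring at the image of $a'$.

By Lemma 2.1, the exceptional divisor and the two strict transforms have extended ideals $(b^m)$, $(1)$ and $(b^{n-m})$. The other ideals are unchanged. This completes the induction.

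At the last stage we get $R'=\widetilde S$. Also, each $e_l$ is a unit times some $b^m$, so $\psi$ is surjective. ∎

**Proposition 4.3.** *Suppose that $(V,E)$ has a resolving family. After the blowups of Lemma 4.1, the strict transform $V'$ is regular and transversal to $E'$.*

*Proof.* Outside $E'$ there is nothing to prove. Fix $a'\in V'\cap E'$ as above, and put $O'=\mathcal O_{V',a'}$.

The ideal $I_{Z_0}O'$ is generated by a monomial in the $e_l$, which is a nonzerodivisor. Hence we obtain a local homomorphism $O\to O'$, where $O=\mathcal O_{Y,y}$ for some $y\in D$. Both $V'$ and $Y$ contain $V\setminus E$ as a dense open subset, and the components of $Y$ are disjoint. So $O\subseteq O'$ are domains with the same fraction field.

Write $\varphi=\varphi_y$. The ideal $I_{B_i}O$ is principal, and $b_i$ generates its extension to $O'$. Since $O\to O'$ is local, $b_i$ already generates $I_{B_i}O$. Consequently, the elements of $I_{B_i,a}/b_i$ restrict to elements of $O$, and
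$$b^m|_V=(\text{unit of }O)\cdot x^{\varphi(m)}\qquad(m\in\mathbb Z^s).\tag{1}$$

We claim that
$$\varphi^{-1}(\mathbb N^t)\subseteq\psi^{-1}(\mathbb N^c).\tag{2}$$
It suffices to consider $m\in\Gamma$ with $\varphi(m)\in\mathbb N^t$. By Lemma 4.1(b), either $b^m$ or $b^{-m}$ lies in $R'$. Suppose $b^{-m}\in R'$. Its restriction to $V'$ has an inverse in $O$ by (1), so $b^{-m}$ is a unit of $R'$. In both cases $b^m\in R'$, which proves (2).

Applying (2) to $m$ and $-m$ gives $\ker\varphi\subseteq\ker\psi$. Both maps are surjective, so $\psi=\chi\circ\varphi$ for a surjection $\chi:\mathbb Z^t\to\mathbb Z^c$. Set
$$P=\chi^{-1}(\mathbb N^c)=\varphi\big(\psi^{-1}(\mathbb N^c)\big)\cong\mathbb N^c\oplus\mathbb Z^{t-c}.$$
By (2), the monoid $P$ contains $\mathbb N^t$.

By (1), the ring $O[x^n:n\in P]$ is contained in $O'$ and contains the image of $S$. Lemma 4.2 shows that $O'$ is a localization of this ring.

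Choose Laurent monomials $w_1,\dots,w_c$ in the $x_l$ whose exponents map under $\chi$ to the standard basis of $\mathbb Z^c$. Choose $w_{c+1},\dots,w_t$ whose exponents form a basis of $\ker\chi$. By (1), for $l\leq c$ the element $w_l$ is a unit of $O'$ times $e_l|_{V'}$.

Lemma 2.3 now shows that $O'$ is regular and that $e_1,\dots,e_c$ restrict to part of a regular system of parameters. This is the required transversality. ∎

# 5. Existence and construction of resolving families

## 5.1 Ideals attached to a log resolution

Call a reduced scheme $V$ *resolvable* in either of two cases:

- $\dim V\leq3$;
- $V$ is quasi-projective over $K$, and statement (a) of Theorem 2 holds in dimension $\dim V$.

The first two paragraphs of the next proof follow an argument of Kollár and Witaszek [KW21].

**Lemma 5.1.** *Let $V$ be resolvable of dimension $d$, let $T\supseteq\operatorname{Sing}(V)$ be closed and nowhere dense, and put $U=V\setminus T$. There are ideals $I_0,\dots,I_d\subseteq\mathcal O_V$, trivial on $U$, such that:*

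1. *The blowup $\sigma:Y\to V$ of $I_0$ is a log resolution of $(V,T)$.*
2. *The divisor $\sigma^{-1}(T)$ is a union of regular divisors $D_1,\dots,D_d$.*
3. *We have $I_j\mathcal O_Y=I_0\mathcal O_Y\cdot\mathcal O_Y(-D_j)$ for $1\leq j\leq d$.*

*Moreover, $Y$ can be chosen to dominate finitely many given $U$-admissible blowups of $V$.*

*Proof.* Choose a proper birational morphism $Y_1\to V$ which is an isomorphism over $U$, with $Y_1$ regular. By (P3), there is a $U$-admissible blowup $V_1=\operatorname{Bl}_JV$ dominating $Y_1$ and the given blowups.

Next we find a regular $U$-admissible blowup $Y\to Y_1$ which dominates $V_1$ and on which the preimage of $T$ is an snc divisor. If $d\leq3$, make $J\mathcal O_{Y_1}$ invertible by (P2), and apply (P1) to the preimage of $T$. In the other case, take a log resolution of $V_1$ and the preimage of $T$, one component at a time. It is projective over the regular scheme $Y_1$ and an isomorphism over $U$, so it is $U$-admissible by [Har77, Exercise II.7.11(c)]. In both cases, $Y\to V_1$ is the blowup of the pullback of the ideal defining $Y\to Y_1$. So $Y\to V$ is $U$-admissible by (P3).

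Now perform the barycentric subdivision of the boundary of $Y$. That is, blow up the intersections of $d$ components, then the strict transforms of the intersections of $d-1$ components, and so on down to two components.

Let $D_1$ be the strict transform of the old boundary. For $j\geq2$, let $D_j$ be the union of the divisors created from $j$-fold intersections. The components of each $D_j$ are pairwise disjoint, so $D_j$ is regular.

The resulting morphism $\sigma:Y\to V$ is still the blowup of an ideal $I$ trivial on $U$. Write $I\mathcal O_Y=\mathcal O_Y(-A)$, which is a $\sigma$-ample sheaf. For large $m$, we have $\sigma_*\mathcal O_Y(-mA)=I^m$, and each $\mathcal O_Y(-mA-D_j)$ is generated by its direct image. Take
$$I_0=I^m,\qquad I_j=\sigma_*\mathcal O_Y(-mA-D_j)\subseteq I^m.\qquad∎$$

## 5.2 General hypersurfaces through a subscheme

In this section and the next, $W$ is a regular quasi-projective variety over $K$ and $X\subsetneq W$ is a subvariety. Fix a finite-dimensional very ample linear system $\Lambda''$ on $W$.

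For an ideal $J\subseteq\mathcal O_W$, choose a line bundle $L$ and a finite-dimensional space $\Lambda'$ of sections generating $J\otimes L$. Let $\Lambda(J)$ be the span of the products of elements of $\Lambda'$ and $\Lambda''$.

The next lemma is a variant of the Bertini theorem of Kleiman and Altman [KA79].

**Lemma 5.2.** *Let $\mathcal B$ be an arrangement of divisors, and let $J\supseteq I_X$ be an ideal with $\dim V(J)<\rho(X,\mathcal B)$. Then $\mathcal B$ and the zero scheme of a general member of $\Lambda(J)$ form an arrangement of regular divisors.*

*Proof.* The system $\Lambda(J)$ embeds $W\setminus V(J)$ in a projective space. On that open set, a general member is transversal to all strata of $\mathcal B$ by Bertini's theorem.

Let $a\in V(J)$ be a closed point. A section fails the required condition at $a$ exactly when it lies in the kernel of
$$\Lambda(J)\longrightarrow\mathfrak m_a\Big/\Big(\mathfrak m_a^2+\sum_{B_i\ni a}I_{B_i,a}\Big),$$
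where the line bundle has been trivialized at $a$. Since $\Lambda(J)$ generates $J_a\supseteq I_{X,a}$, this map has rank at least $\rho(X,\mathcal B)$.

The pairs consisting of such a point and a failing section form a constructible set. Its dimension is at most
$$\dim V(J)+\dim\Lambda(J)-\rho(X,\mathcal B)<\dim\Lambda(J).$$
So its image in $\Lambda(J)$ is not dense. ∎

## 5.3 Resolving families of bounded codimension

**Proposition 5.3.** *Let $E$ be an snc divisor. Let $V\subseteq X$ be a resolvable closed subset of pure dimension $i\geq1$, with $V\setminus E$ regular and dense. Suppose that*
$$\rho(X,E)\geq r_i+i-1.$$
*Then there is a sequence of blowups, in regular centers which lie in the preimage of $E$ and have snc with it, such that $V'$ is regular and transversal to the preimage $E'$ of $E$. Moreover,*
$$\rho(X',E')\geq\rho(X,E)-r_i.$$

*Proof.* Apply Lemma 5.1 to $(V,V\cap E)$. Let $J_j\subseteq\mathcal O_W$ be the preimage of $I_j\subseteq\mathcal O_V$. Then $J_j\supseteq I_X$ and $\dim V(J_j)\leq i-1$.

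We will choose $2i+2$ sections of $\Lambda(J_0)$, and $i+1$ sections of $\Lambda(J_j)$ for each $1\leq j\leq i$. This makes $r_i$ sections in total. Let $Z_j$ be the common zero scheme of the sections taken from $\Lambda(J_j)$.

*Conditions on $Y$.* The system $\Lambda(J_j)$ generates a twist of the invertible ideal $I_j\mathcal O_Y$. Since $\dim Y=i$, so do $i+1$ general members. Thus a general choice gives $I_{Z_j}\mathcal O_Y=I_j\mathcal O_Y$ for all $j$. In particular, $Z_0\cap V\subseteq E$.

Generators of a twist of $I_0$ embed $Y$ in the product of $V$ and a projective space. Composing with the Segre embedding shows that $\Lambda(J_0)$ embeds $Y$ in a projective space.

The secant and tangent varieties of $Y$ have dimension at most $2i+1$. So $2i+2$ general members define a morphism $Y\to\mathbb P^{2i+1}$ which is injective on points and on tangent spaces. The induced morphism $Y\to V\times\mathbb P^{2i+1}$ is also proper, hence a closed embedding.

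Its image is the closure of the graph of the chosen sections over $V\setminus E$. This closure is the blowup of $I_{Z_0}\mathcal O_V$. So conditions 2 and 3 for a resolving family hold on a dense open set of choices.

*Conditions on $W$.* Choose the sections one at a time, and add each zero divisor to the arrangement of components of $E$. By Lemma 2.4, the reserve before each choice is at least
$$\rho(X,E)-(r_i-1)\geq i>\dim V(J_j).$$
So Lemma 5.2 applies each time. Successive general choices can be made inside the dense open set found above. Then $Z_0,\dots,Z_i$ form a resolving family.

The reserve of $X$ with respect to $E$ and this family is at least $\rho(X,E)-r_i$. Apply Proposition 4.3, and afterwards omit the strict transforms of the $Z_j$ from the arrangement. By Lemma 2.4, neither operation lowers the reserve. ∎

**Remark.** The construction of $Z_0$ uses no normal crossings on $Y$. Suppose that $X$ has dimension $d$, has any projective resolution, and satisfies $\dim W\geq\operatorname{edim}X+3d+1$. Then a single blowup in a regular center makes its strict transform regular. As explained in Chapter 3, this is weaker than an embedded resolution.

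# 6. Conclusions

## 6.1 Threefolds over an algebraically closed field

*Proof of Theorem 1.* We may assume $T\neq\emptyset$. Since $\dim T\leq2$, we can apply (P1) to $T\subset W$. This gives $W_1\to W$ such that the preimage of $T$ is an snc divisor $E_1$.

All centers lie in the strict transforms of $T$, hence in those of $X$. By Lemma 2.4(3), the strict transform $X_1$ satisfies
$$\rho(X_1,E_1)\geq\dim W-\operatorname{edim}X\geq22=r_3+2.$$
Also, $X_1\setminus E_1\cong X\setminus T$ is regular and dense in $X_1$.

Proposition 5.3 with $V=X_1$ makes the strict transform regular and transversal to the preimage of $T$. All centers lie over $T$ and have snc with the exceptional divisor. ∎

**Corollary 6.1.** *A threefold $X$ over $K$ has an embedded resolution in each of the following situations, where $W$ is regular and quasi-projective.*

1. *$X\subset W$ is arbitrary and is placed in the zero section of $W\times\mathbb A^{22}$.*
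2. *$X\subset\mathbb P^m$, with $m\geq4$, is re-embedded by the cubic Veronese map.*
3. *$X\subset W$ is a local complete intersection whose multiplicities are at most $2^{\dim W-25}$.*

*Proof.* The first case is immediate. For the second, $\binom{m+3}{3}-1-m\geq30$. For the third, a complete intersection point of embedding dimension $3+c$ is defined by $c$ equations of order at least two. Its multiplicity is therefore at least $2^c$. ∎

## 6.2 Varieties of arbitrary dimension

*Proof of Theorem 2.* Assume (b). Embed $V$ as a closed subvariety of a regular quasi-projective variety, and multiply that variety by $\mathbb A^{N(d)}$. The strict transform under an embedded resolution of $(V,T)$ is a log resolution. So (a) holds.

Assume (a). Since $N(d)$ increases with $d$, we may suppose $\dim X=d$. Put $S_d=X$ and $S_{d-1}=T$. For $0\leq i<d$, let $S_{i-1}$ be the union of $\operatorname{Sing}(S_i)$ and the components of $S_i$ of dimension less than $i$. Then $S_{-1}=\emptyset$, and each $S_i\setminus S_{i-1}$ is either empty or regular of pure dimension $i$.

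For $i=1,\dots,d$, we construct sequences of blowups $W_i\to W$ with three properties:

- The centers are regular, lie over $S_{i-1}$, and have snc with the exceptional divisors.
- The preimage $E_i$ of $S_{i-1}$ is an snc divisor.
- The strict transform $X_i$ satisfies $\rho(X_i,E_i)\geq d-1+\sum_{j=i}^d r_j$.

For $i=1$, blow up the finite set $S_0$ and use Lemma 2.4(3).

Given $W_i$, let $V\subseteq X_i$ be the closure of the preimage of $S_i\setminus S_{i-1}$. If it is empty, put $W_{i+1}=W_i$. Otherwise Proposition 5.3 applies. It makes $V'$ regular and transversal to the preimage of $E_i$, and lowers the reserve by at most $r_i$.

If $i<d$, blow up $V'$ to obtain $W_{i+1}$. The preimage of $S_i$ is now an snc divisor. By Lemma 2.4(3), this last blowup does not lower the reserve.

If $i=d$, then $V=X_d$, and we have obtained an embedded resolution of $(X,T)$. ∎

## 6.3 Threefolds over an excellent ring

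Here we replace the general hypersurfaces by explicit graphs.

*Proof of Theorem 3.* Apply (P1) to $T\subset W$. Write the resulting sequence as
$$W_h\to\dots\to W_0=W,$$
with centers $C_l\subset W_l$. Let $X_h$ be the strict transform of $X$. Let $F_l$ be the sum of the pullbacks to $W_l$ of the exceptional divisors of the first $l$ blowups.

The ideals $\mathcal O(-F_l)I_{C_l}$ vanish only over $T$. So there is a $k\geq1$ such that
$$I_T^k\mathcal O_{W_l}\subseteq\mathcal O_{W_l}(-F_l)\,I_{C_l}\qquad(0\leq l<h).\tag{3}$$

Put $d=\dim X$ and apply Lemma 5.1 to $(X,T)$, choosing $Y$ to dominate both $X_h$ and $\operatorname{Bl}_TX$. Let $J_j\subseteq\mathcal O_W$ be the preimage of $I_j$.

Choose a line bundle $L$, trivial if $W$ is affine, such that each $I_T^kJ_j\otimes L$ is generated by a finite tuple $f_j$ of global sections. Put $f=(f_0,\dots,f_d)$, and let $n$ be its total length. Let $\mathbb V$ be the total space of $L^{\oplus n}$, with corresponding blocks of fiber coordinates $u=(u_0,\dots,u_d)$.

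*The first blowups.* Blow up the centers $C_l$ successively inside the strict transforms of the zero section. Denote the resulting schemes by $\mathbb V_l$. The strict transform of the zero section in $\mathbb V_l$ is $W_l$.

It has an open neighborhood equal to the total space of $L(-F_l)^{\oplus n}$ over $W_l$. This follows by induction: in the chart of a local generator $z$ of $I_{C_l}$, the fiber coordinates are divided by $z$.

The preimage $E$ of $T$ in $\mathbb V_h$ is an snc divisor, and the strict transform of $X$ is $X_h$.

Let $U_j\subset\mathbb V_h$ be the strict transform of $V(u_j)$. The $U_j$ and the components of $E$ form an arrangement. Indeed, at each step the center, the exceptional components and the transforms of the $V(u_j)$ are coordinate subspaces for one regular system of parameters. The chart computation of Lemma 2.1 shows that their transforms again use disjoint sets of parameters.

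*The graphs.* Let $\tau$ be the translation $u\mapsto u+f$ of $\mathbb V$. We claim that it lifts to every $\mathbb V_l$ and preserves the exceptional divisors.

Suppose that it has been lifted to $\mathbb V_l$. On the neighborhood just described, it is translation by $f$, viewed as a section of $L(-F_l)^{\oplus n}$. By (3), this section is regular and vanishes on $C_l$. So the lift preserves $C_l$ and lifts to the next blowup.

Set $Z_j=\tau(U_j)\subset\mathbb V_h$. These sets form an arrangement with the components of $E$, and
$$I_{Z_j}\mathcal O_{X_h}=I_T^kI_j\cdot\mathcal O_{X_h}(F_h).$$
In particular, $Z_0\cap X_h\subseteq E$.

The blowup of $I_{Z_0}\mathcal O_{X_h}$ dominates $\operatorname{Bl}_{I_0}X=Y$. It is also dominated by $Y$, since $Y$ dominates $X_h$ and makes both $I_T$ and $I_0$ invertible. So this blowup equals $Y$. Finally, Lemma 5.1(3) gives
$$I_{Z_j}\mathcal O_Y=I_{Z_0}\mathcal O_Y\cdot\mathcal O_Y(-D_j).$$

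Thus $Z_0,\dots,Z_d$ form a resolving family for $(X_h,E)$ in $\mathbb V_h$. Proposition 4.3 completes the embedded resolution. ∎
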